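\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\frakh}{\mathfrak{h}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\age}{age}

\begin{document}
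\title[Poles of Motivic Zeta Functions of K3 Surfaces]{Poles of the Motivic Zeta Function of a Degeneration of K3 Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} We determine exactly which rational numbers are poles of the motivic zeta function of an algebraic degeneration of projective K3 surfaces, with no semistability hypothesis. Apart from the largest, the poles record the jumps in the number of monodromy orbits on the Dynkin diagrams of certain root systems, which are defined by the vanishing of periods. We deduce the converse of a theorem of Halle and Nicaise: if there is only one pole, then an equivariant Kulikov model exists. We also show that the greatest possible number of poles is twenty. \end{abstract}

\maketitle

\section{Introduction}

In this paper we find all of the poles of the motivic zeta function of a degeneration of K3 surfaces. We give two applications: a necessary and sufficient condition for the existence of an equivariant Kulikov model, and a sharp bound for the number of poles.

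By the theorem of Kulikov \cite{kul} and Persson-Pinkham \cite{pp}, a degeneration of K3 surfaces acquires a semistable model with trivial canonical bundle after a base change. The motivic zeta function, introduced by Halle and Nicaise \cite{hn1} \cite{hn2} as a global counterpart of Igusa's zeta function, records what happens before this base change is made. Stewart and Vologodsky \cite{sv} computed it for semistable degenerations, where it has one pole. Halle and Nicaise \cite{hn2} located the largest pole in general. They proved that it is the only pole whenever the Galois group of the base change acts on some Kulikov model, and they exhibited a quartic surface with two poles. Further classes of degenerations were then treated by Jaspers \cite{jas}, Overkamp \cite{ove} and Lunardon \cite{lun}.

This leaves two questions: where the remaining poles lie, and whether their absence forces the existence of an equivariant Kulikov model. The main difficulty in both is cancellation. A model supplies a list of candidate poles, most of which are spurious, and one has to decide which of them survive.

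Theorem \ref{main} and its corollaries answer both questions. In order to give a short version, let $\omega$ be a relative $2$-form and let $-m_0$ be the largest pole. For $m>m_0$, let $R_m$ be the set of classes $\alpha\in H_2(X_t,\Z)$ with $\alpha^2=-2$, whose monodromy orbit is finite and has sum zero, and whose period $\int_\alpha\omega$ is $O(|t|^m)$.

\begin{theorem} Each $R_m$ is a root system, possibly empty. Let $\rho(m)$ be the number of orbits of the monodromy on the nodes of its Dynkin diagram. Then:
\begin{itemize}
\item The poles of the motivic zeta function are $-m_0$ and the numbers $-m$ for which $\rho$ is discontinuous at $m$.
\item There is exactly one pole if and only if the degeneration has an equivariant Kulikov model.
\item There are at most $20$ poles, and this bound is attained.
\end{itemize}
\end{theorem}

It is necessary to count orbits here, since the root system $R_m$ can shrink without producing a pole (Remark \ref{nonpole}). We work throughout with families defined over an algebraic curve, and with coefficients in the localised Grothendieck ring of varieties without group action.

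\section{Background Material}\label{background}

Let $C$ be a smooth complex algebraic curve, which we shrink freely around a point $0\in C$, and let $t$ be a local parameter at $0$. By a \emph{degeneration} we mean a smooth projective morphism $X\to C-\{0\}$ whose fibres $X_t$ are K3 surfaces. We fix a nowhere vanishing algebraic relative $2$-form $\omega$ on $X$. A \emph{model} is a normal, proper and flat extension of $X$ over $C$.

If $E$ is a component of multiplicity $N$ in the central fibre of a model, put $\nu=1+\ord_E(\omega\wedge dt/t)$. We denote by $m_0$ the minimum of $\nu/N$ over all $E$ and all models.

Let $X(n)$ be the base change of $X$ by $s^n=t$. It carries the automorphism $\sigma(x,s)=(x,\zeta^{-1}s)$, where $\zeta=e^{2\pi i/n}$. The monodromy $\theta$ of $X$ on $H_2(X_t,\Z)$ is $\sigma_*$ followed by parallel transport from $\zeta^{-1}s$ to $s$. An \emph{equivariant Kulikov model} is a model of some $X(n)$, allowed to be an algebraic space, which is smooth with trivial canonical bundle, has a reduced normal crossing central fibre, and to which $\sigma$ extends.

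Put $K(d)=\C((t^{1/d}))$, let $R(d)$ be its valuation ring, and let $\overline K=\bigcup_d K(d)$, with valuation $v$ normalised by $v(t)=1$. Let $\calM=K_0(\mathrm{Var}_\C)[\LL^{-1}]$, where $\LL=[\A^1]$, and let $\calM'\supset\calM$ be obtained by formally adjoining all rational powers of $\LL$. The Euler characteristic extends to $\chi\colon\calM'\to\Z$ with $\chi(\LL^q)=1$.

We use the motivic integral of Loeser and Sebag \cite{ls}, in the generality of \cite{nic}. A \emph{weak N\'eron model} of a smooth rigid variety $U$ over $K(d)$ is a smooth formal $R(d)$-scheme of finite type, whose generic fibre is open in $U$ and contains $U(K(d))$. If one exists and $\omega$ is a nowhere vanishing top form on $U$, then
\[\vol_d(U):=\sum_D\,[D]\,\LL^{-\ord_D\omega}\in\calM\]
is independent of its choice; here $D$ runs over the connected components of the special fibre. Hence $\vol_d$ is additive on finite disjoint unions, and is unchanged when $\omega$ is multiplied by a function of absolute value one. The \emph{motivic zeta function} is
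\[Z(T)=\sum_{d\geq1}\vol_d(X)\,T^d.\]
Call a finite set $P\subset\Q$ \emph{admissible} if $Z(T)$ lies in the ring generated over $\calM[T]$ by the series $(1-\LL^aT^b)^{-1}$ with $b>0$ and $a/b\in P$. We will find that there is a smallest admissible set, and we call its elements the \emph{poles} of $Z$. We shall need the following result.

\begin{theorem} \label{hnthm} \textup{\cite[Section 6]{hn2}} If $X$ has an equivariant Kulikov model, then $\{-m_0\}$ is admissible. \end{theorem}

All of our volumes will be computed from one formula. Let $\varphi$ be an automorphism of finite order of a smooth surface $U_0$, and let $F$ be a component of its fixed locus. If the eigenvalues of $d\varphi$ along $F$ are $e^{2\pi iq_1}$ and $e^{2\pi iq_2}$ with $0\leq q_j<1$, put $\age(F)=q_1+q_2$. For an invariant locally closed subset $D\subset U_0$ define
\[I(U_0,\varphi;D)=\sum_F\,[F\cap D]\,\LL^{\age(F)}\in\calM',\]
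and omit $D$ when $D=U_0$. The next lemma is a form of a construction of Edixhoven \cite{edi}, which also underlies \cite[Section 6]{hn2}.

\begin{lemma}\label{fixed} Let $d\mid e$ and let $\calU$ be a smooth quasi-projective $R(e)$-scheme of relative dimension two, with a semilinear action of $\mathrm{Gal}(K(e)/K(d))=\langle\sigma^d\rangle$. Let $\varphi$ be the action of $\sigma^d$ on the special fibre $U_0$. Let $\omega$ be an invariant $2$-form on the generic fibre, such that $t^{-m}\omega$ generates $\omega_{\calU/R(e)}$. Then the points of the descended $K(d)$-surface that specialise into $D$ have volume $\LL^{-dm}I(U_0,\varphi;D)$.
\end{lemma}
\begin{proof} The $K(d)$-points in question are the equivariant sections of $\calU$, so they specialise to fixed points. By additivity we may work Zariski locally along a fixed component $F$. Choose \'etale coordinates $z_1,z_2$ with $z_j\circ\sigma^d=e^{-2\pi ia_j}z_j$ and $0\leq a_j<1$. By Hensel's lemma, an equivariant section is given by a point of $F$ together with values $z_j=t^{a_j/d}u_j$ that reduce to its coordinates, where $u_j\in R(d)$. Thus the $u_j$ are \'etale coordinates on a weak N\'eron model with special fibre $F\times\A^c$, where $c$ is the number of nonzero $a_j$. The order of $\omega$ on it is $dm+a_1+a_2$, and $c-a_1-a_2=\age(F)$.
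\end{proof}

We finish by recalling the deformation theory of a rational double point (RDP). Let $S=\C^2/\Gamma$ with $\Gamma\subset SL_2(\C)$ finite and nontrivial, and let $\tilde S\to S$ be the minimal resolution, with exceptional locus $E$. The lattice $Q=H_2(\tilde S,\Z)$ is a negative definite root lattice, whose simple roots are the components of $E$. Let $W$ be its Weyl group and put $\frakh=\mathrm{Hom}(Q,\C)$.

Let $G\subset GL_2(\C)$ be generated by the scalars and one element of finite order that normalises $\Gamma$. As $G$ is diagonalisable, we may write $S=\{f(x_1,x_2,x_3)=0\}$, where the $x_i$ and $f$ are eigenvectors for $G$. A monomial basis $\mu_j$ of the Jacobian algebra gives the miniversal deformation
\[\calS=\Big\{f(x)+\sum_j b_j\mu_j(x)=0\Big\}\longrightarrow\mathrm{Def},\]
on which $G$ acts. Denote the fibres by $S_b$. The scalars act on $x_i$ and $b_j$ with positive weights $w_i$ and $e_j$. The relative $2$-form $\eta$ given by the residue of $dx_1\wedge dx_2\wedge dx_3$ satisfies $g^*\eta=\det(g)\eta$ for $g\in G$.

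\begin{theorem}\label{rdp} \textup{\cite{bri} \cite{loo} \cite{slo}} There are an isomorphism $\frakh/W\cong\mathrm{Def}$ and a projective morphism $\tilde\calS\to\calS\times_{\mathrm{Def}}\frakh$, compatible with the scalars, such that:
\begin{itemize}
\item[(i)] $\tilde\calS\to\frakh$ is smooth and differentiably trivial, and its fibre $\tilde S_\varpi$ is the minimal resolution of $S_b$, where $b$ is the image of $\varpi$. This gives a marking $H_2(\tilde S_\varpi,\Z)=Q$.
\item[(ii)] On $\tilde S_\varpi$ we have $\int_\alpha\eta=\varpi(\alpha)$.
\item[(iii)] The exceptional curves on $\tilde S_\varpi$ are positive roots, and they form a base of the system of roots $\alpha$ with $\varpi(\alpha)=0$.
\item[(iv)] The markings of a smooth fibre $S_b$ form one $W$-orbit. For small $b$, the inclusion of the Milnor fibre in $S_b$ is a homotopy equivalence.
\end{itemize}
\end{theorem}

\section{Zeta Functions of Degenerations of K3 Surfaces}

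Suppose that $\alpha\in H_2(X_t,\Z)$ has a finite $\theta$-orbit. Then $\int_\alpha\omega$ is a Puiseux series in $t$. Its order $\ord(\alpha)\in\Q\cup\{\infty\}$ is constant along the orbit.

\begin{definition} For $m>m_0$, let $R_m$ be the set of $\alpha\in H_2(X_t,\Z)$ such that $\alpha^2=-2$, the $\theta$-orbit of $\alpha$ is finite with sum zero, and $\ord(\alpha)\geq m$. \end{definition}

An automorphism $\psi$ of a root system $\Psi$ with a chosen base is uniquely a product of an element of the Weyl group and a diagram automorphism $\bar\psi$. We write $o(\Psi,\psi)$ for the number of orbits of $\bar\psi$ on the base; it does not depend on the base. Our main result is the following.

\begin{theorem}\label{main} Let $X$ be a degeneration of K3 surfaces.
\begin{itemize}
\item[(i)] The $R_m$ are subsystems of one finite A-D-E root system, and are empty for large $m$. Put $\rho(m)=o(R_m,\theta)$ and $\rho(m^+)=\lim_{\epsilon\downarrow0}\rho(m+\epsilon)$.
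\item[(ii)] There are periodic functions $A_m\colon\Z_{>0}\to\calM'$, zero for all but finitely many $m$, such that
\[Z(T)=Z_0(T)+\sum_{m>m_0}\sum_{d\geq1}A_m(d)\,\LL^{-dm}T^d,\]
where $Z_0(T)$ is a rational function over $\calM'$ whose denominator is a product of factors $1-\LL^aT^b$ with $a/b=-m_0$.
\item[(iii)] The mean value of $\chi(A_m(d))$ is $\rho(m^+)-\rho(m)$. This number is never positive, and if it is zero then $A_m$ vanishes identically.
\item[(iv)] The set of poles of $Z(T)$ is $\{-m_0\}\cup\{-m:\rho(m)>\rho(m^+)\}$.
\end{itemize}
\end{theorem}

In particular, every pole other than $-m_0$ is simple. The functions $A_m$ are given explicitly by equations \eqref{Ac} and \eqref{Am}.

\begin{cor}\label{kulcor} The following are equivalent:
\begin{itemize}
\item[(a)] $Z(T)$ has exactly one pole;
\item[(b)] $R_m$ is empty for all $m>m_0$;
\item[(c)] $X$ has an equivariant Kulikov model.
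\end{itemize}
\end{cor}

\begin{cor}\label{twenty} $Z(T)$ has at most $20$ poles. There is a degeneration of double sextics for which it has exactly $20$. \end{cor}

Table \ref{minustab} lists the orbit numbers in the case where $\theta$ acts as $-1$, from which our examples will be drawn.

\begin{table}
\caption{Orbits of $-1$ on the irreducible Dynkin diagrams.}
\label{minustab}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$\Psi$ & $A_n$ & $D_{2n}$ & $D_{2n+1}$ & $E_6$ & $E_7$ & $E_8$\\
\hline
$o(\Psi,-1)$ & $\lceil n/2\rceil$ & $2n$ & $2n$ & $4$ & $7$ & $8$\\
\hline
\end{tabular}
\end{table}

\subsection{Relation to Other Results}

When $\theta$ is unipotent, every finite orbit is a single point, so the $R_m$ are empty. This agrees with the calculation of Stewart and Vologodsky \cite{sv}. If instead $X$ has a smooth model whose central fibre is a K3 surface with one node, then $\theta$ is a reflection and $R_m$ is of type $A_1$ for $m_0<m\leq m_0+\frac12$ and empty afterwards. This accounts for the second pole of the quartic in \cite{hn2}.

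Earlier work on additional poles has been directed at the monodromy property, which asks that $e^{2\pi iq}$ be a monodromy eigenvalue for each pole $q$. Jaspers \cite{jas} studies it, and computes the poles, for surfaces having a model without triple points. Overkamp \cite{ove} proves it for Kummer surfaces by constructing equivariant Kulikov models. Lunardon \cite{lun} studies it for models with A-D-E singularities, which is the setting nearest to ours. The property is only a necessary condition on a pole, and it follows from Theorem \ref{main}: the coefficient of $t^m$ in the periods is an eigenfunctional for $\theta$ with eigenvalue $e^{2\pi im}$, and the pole $-m_0$ is dealt with in \cite{hn2}. It gives no information on which candidates actually occur, and so does not lead to Corollary \ref{kulcor}.

That a Weyl group element can obstruct the descent of a simultaneous resolution is familiar from the work of Liedtke-Matsumoto \cite{lm} and Chiarellotto-Lazda-Liedtke \cite{cll} on good reduction. The filtration of a root system by valuations appears in Goresky-Kottwitz-MacPherson \cite{gkm}. In type $A$ it is the cluster picture of \cite{ddmm}, from which we borrow a term.

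\section{Equivariant Models}

We begin by constructing a model on which $\sigma$ acts, and which fails to be a Kulikov model at only finitely many points.

\begin{prop}\label{model} For every sufficiently divisible $n$ there is a projective model $\calY$ of $X(n)$, to which $\sigma$ extends, with the following properties.
\begin{itemize}
\item[(i)] The central fibre $Y_0$ is reduced and $t^{-m_0}\omega$ generates the relative dualising sheaf.
\item[(ii)] There is a finite set $\Sigma$ of RDP's of $Y_0$, outside which $\calY$ is smooth and $Y_0$ has simple normal crossings.
\item[(iii)] Distinct components of $Y_0$ that meet lie in distinct $\sigma$-orbits.
\end{itemize}
\end{prop}
\begin{proof} By \cite[Theorem 2.2.6]{nx}, $X$ has a projective $\Q$-factorial model $\calX$, with reduced central fibre $D$, such that $(\calX,D)$ is dlt and $K_\calX+D$ is relatively $\Q$-trivial. The divisor of $\omega\wedge dt/t$, as a section of $K_\calX+D$, is therefore a rational multiple of the full central fibre. As log discrepancies are non-negative, that multiple is $m_0$.

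Let $n$ be divisible by the multiplicities and by the denominator of $m_0$, and let $\calY'$ be the normalised base change of $\calX$. Its central fibre $Y_0'$ is reduced, and $K_{\calY'}+Y_0'$ is the pull-back of $K_\calX+D$. So (i) holds on $\calY'$. By \cite[Proposition 5.20]{km}, the pair $(\calY',Y_0')$ is log canonical, and its log canonical centres lie over strata of $D$. Let $y\in Y_0'$ lie over $x\in D$. There are three cases.

If $x$ lies on one component of $D$, then $(\calY',Y_0')$ is plt at $y$. Hence $Y_0'$ is normal and log terminal there \cite[Theorem 5.50 and Proposition 5.51]{km}. Its canonical divisor is Cartier, so $y$ is a smooth point or an RDP of $Y_0'$. Let $\Sigma$ be the set of these RDP's.

If $x$ lies on three components, then $(\calX,D)$ has simple normal crossings at $x$, and $(\calY',Y_0')$ is toroidal at $y$.

Suppose finally that $x$ lies on exactly two components $D_1$ and $D_2$, of multiplicities $N_1$ and $N_2$. Working with analytic germs, choose functions $f_i$ with divisors $kD_i$. After absorbing a unit we have $t^k=f_1^{N_1}f_2^{N_2}$. Let $V$ be a connected component of the normalisation of the cover $g_i^{kn}=f_i$. This is an abelian cover of $(\calX,x)$, branched in codimension one only along $D_1\cup D_2$, and the divisors $G_i=\{g_i=0\}$ are reduced. So $(V,G_1+G_2)$ is log canonical, and the closed point is not a log canonical centre.

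It follows that $(V,G_1)$ is plt, so $G_1$ is normal. By adjunction $(G_1,G_2|_{G_1})$ is plt, so the scheme $G_1\cap G_2$ is a smooth curve. Thus $V$ is smooth, with coordinates $(g_1,g_2,z)$, where we may take $z$ to be an eigenvector of the Galois group. A constant multiple of $g_1^{N_1}g_2^{N_2}$ is an $n$th root of $t$, so $(\calY',y)\cong V/H$ for a subgroup $H$ of the Galois group. By (i), the sheaf $\omega_V(G_1+G_2)$ has an $H$-invariant generator. This is a unit multiple of $d\log g_1\wedge d\log g_2\wedge dz$, so $H$ fixes $z$. Therefore $(\calY',Y_0')$ is toroidal at $y$ in this case too.

The toroidal structure on $\calY'-\Sigma$ is described by the cones over a complex of lattice simplices of dimension at most two. The vertices of each simplex lie over distinct components of $D$, so no simplex contains two points of one $\sigma$-orbit. Perform star subdivisions at all of the lattice points of this complex, one orbit at a time. This gives a projective, equivariant and crepant modification $\calY\to\calY'$ satisfying (i) and (iii). A lattice segment or triangle with no lattice points other than its vertices is unimodular, which gives (ii).
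\end{proof}

From now on $\calY$ denotes any model with these properties. The vanishing lattices of the points of $\Sigma$ are negative definite and mutually orthogonal, so their direct sum embeds in $H_2(X_t,\Z)$. Let $\Phi$ be the root system of this direct sum. It is preserved by $\theta$. The next result shows that $\Phi$ contains all of the classes that occur in Theorem \ref{main}.

\begin{prop}\label{local} For all $m>m_0$ we have $R_m\subset\Phi$. \end{prop}
\begin{proof} Let $\alpha\in R_m$. As its orbit has sum zero, $\alpha$ is orthogonal to the class of a $\sigma$-invariant ample divisor on $\calY$.

Make a further base change, after which $\alpha$ is monodromy invariant and the points of $\Sigma$ admit simultaneous resolutions. Restore normal crossings by star subdivisions as above, and then resolve $\Sigma$ simultaneously. Over a small disc, we obtain a Kulikov model $\pi\colon\calK\to\Delta$, with central fibre $K_0=\bigcup V_i$. It carries a line bundle $L$ with $L.\alpha=0$, which has degree zero on the exceptional curves over $\Sigma$ and positive degree on every other curve in $K_0$.

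We first extend the Poincar\'e dual of $\alpha$ to a class $a\in H^2(\calK,\Z)$. Since $H^1(X_t,\Z)=0$, the Wang sequence identifies $H^2(\calK-K_0,\Z)$ with the invariant classes. The obstruction to extending lies in $H^3(\calK,\calK-K_0;\Z)\cong H_3(K_0,\Z)$. It is torsion, by the local invariant cycle theorem applied to a projective model dominating $\calK$. But $H_3(K_0,\Z)$ is torsion free, because $H^4(K_0,\Z)$ is. So $a$ exists.

The sheaf $R^2\pi_*\calO_\calK$ is invertible, commutes with base change and is dual to the sheaf generated by $t^{-m_0}\omega$. The image of $a$ in it is given, up to a constant, by the function $t^{-m_0}\int_\alpha\omega$. This vanishes at $0$. Hence $a|_{K_0}=c_1(\calL)$ for a line bundle $\calL$ on $K_0$.

Next we balance the degrees of $\calL$, as one does on nodal curves \cite{os}. Put $d_i=(\calL.L)_{V_i}$ and $e_{ij}=L.(V_i\cap V_j)$. Then $\sum d_i=0$, and $e_{ij}>0$ whenever $V_i$ meets $V_j$. Twisting by $\calO_\calK(\sum h_iV_i)$ does not change $\alpha$, and replaces $d_i$ by $d_i+\sum_je_{ij}(h_j-h_i)$. Twist by an integer vector $h$ that minimises
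\[\tfrac12\sum_{i<j}e_{ij}(h_i-h_j)^2-\sum_id_ih_i.\]
Comparing with the vectors $h\pm1_J$, we see that the new degrees satisfy
\begin{equation}\label{balance}\Big|\sum_{i\in J}d_i\Big|\leq\tfrac12e(J),\qquad\text{where}\quad e(J)=\sum_{i\in J,\ j\notin J}e_{ij},\end{equation}
for every set $J$ of components.

As $\omega_{K_0}$ is trivial, Riemann-Roch gives $\chi(K_0,\calL)=2+\frac12\alpha^2=1$. By Serre duality, one of $\calL^{\pm1}$ has a nonzero section. Let $J$ be the set of components on which it is not identically zero. On these it vanishes along the double curves that lead out of $J$, so $\pm\sum_{i\in J}d_i\geq e(J)$. By \eqref{balance} we get $e(J)=0$, so $J$ contains every component. The divisor of the section has $L$-degree zero, and is therefore supported on the exceptional curves over $\Sigma$. Thus $\alpha$ lies in the sum of the vanishing lattices, and $\alpha\in\Phi$.
\end{proof}

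\section{Normal Crossing Points}

We now divide the points of $X$ according to their specialisations in $Y_0$. Let $X^\circ$ be the rigid subspace of points that specialise to $Y_0-\Sigma$. The following is a local version of Theorem \ref{hnthm}, whose proof we include for completeness.

\begin{prop}\label{nc} The series $\sum_d\vol_d(X^\circ)T^d$ is a rational function whose denominator is a product of factors $1-\LL^aT^b$ with $a/b=-m_0$. If $n\mid d$, then $\LL^{dm_0}\vol_d(X^\circ)$ is the class of a non-empty variety. \end{prop}
\begin{proof} Let $D$ be an open stratum of $Y_0-\Sigma$, lying on the components $V_1,\ldots,V_r$. Locally $s=z_1\cdots z_r$, where $z_i$ is an equation for $V_i$. A $K(d)$-point $y$ can specialise into $D$ only if $\sigma^d$ preserves $D$. In that case $\sigma^d$ preserves each $V_i$, by Proposition \ref{model}(iii). The numbers $\xi_i=d\,v(z_i(y))$ are positive, lie in $\frac1n\Z$ and satisfy $d=n\sum\xi_i$.

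Fix $\xi=(\xi_1,\ldots,\xi_r)$. The substitution $z_i=t^{\xi_i/d}u_i$ defines a smooth $R(nd)$-scheme, whose integral points are those with the given values of $v(z_i)$. The form $t^{-m_0}\omega$ generates its canonical sheaf, since $d\log z_i=d\log u_i$ as relative forms. Its special fibre is the torus bundle
\[U_D=\{u_1\cdots u_r=1\}\longrightarrow D,\]
where $u_i$ is regarded as a nonzero vector in the normal bundle of $V_i$. This does not depend on $\xi$. The Galois generator acts on $U_D$ by the derivative of $\sigma^d$, followed by $u_i\mapsto e^{2\pi i\xi_i}u_i$. This automorphism depends only on $\xi$ modulo $\Z^r$, which also determines $d$ modulo $n$.

By Lemma \ref{fixed}, the contribution of $D$ is therefore
\[\sum_{\xi\in(\frac1n\Z_{>0})^r}I_\xi\cdot(\LL^{-m_0}T)^{n(\xi_1+\cdots+\xi_r)},\]
where $I_\xi\in\calM'$ depends only on $\xi$ modulo $\Z^r$. This is a polynomial divided by $(1-\LL^{-nm_0}T^n)^r$. If $n\mid d$, then $I_\xi=[U_D]$ for integral $\xi$ and $I_\xi=0$ otherwise, which proves the last statement.
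\end{proof}

\section{Rational Double Points}

It remains to study the points that specialise to $\Sigma$. We first prove two preliminary lemmas. If $\psi$ is an automorphism of a root system $\Psi$ with rational span $V$, define its \emph{defect} to be
\[\delta(\Psi,\psi)=o(\Psi,\psi)-\dim V^\psi.\]

\begin{lemma}\label{defect} Let $\Psi^0\subset\Psi$ be the subsystem of roots whose $\psi$-orbit has sum zero. Then $\delta(\Psi,\psi)=o(\Psi^0,\psi)$. In particular $\delta(\Psi,\psi)\geq0$, with equality if and only if $\psi$ preserves a base of $\Psi$. \end{lemma}
\begin{proof} The roots in $\Psi^0$ are those orthogonal to $V^\psi$. Choose $\nu\in V^\psi$ that is orthogonal to no other root. Choose a positive system $\Psi^0_+$ in $\Psi^0$, and $w$ in the Weyl group of $\Psi^0$ such that $w\psi$ preserves it. Then $w\psi$ fixes $\nu$, so it preserves the positive system $\Psi^0_+\cup\{\alpha:\alpha.\nu>0\}$ of $\Psi$. Hence $o(\Psi,\psi)=\dim V^{w\psi}$.

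On the orthogonal complement of $\Psi^0$ we have $w\psi=\psi$. On the span of $\Psi^0$, the map $\psi$ fixes no nonzero vector, whilst the fixed space of $w\psi$ has dimension $o(\Psi^0,\psi)$. This proves the formula. If $\Psi^0$ is empty then $w=1$ and $\psi$ preserves a base, and the converse is clear.
\end{proof}

In the second lemma we use the notation of Theorem \ref{rdp}.

\begin{lemma}\label{lift} Let $g\in G$, and let $\bar g$ be the diagram automorphism of $Q$ given by its action on the components of $E$. Then the maps $H_2(S_b,\Z)\to H_2(S_{gb},\Z)$ induced by $g$ on smooth fibres lie, in any markings, in the coset $W\bar g$. Moreover $g$ lifts to an automorphism of $\tilde\calS$, which covers the action on $\frakh$ defined by
\[(g\varpi)(\bar g\alpha)=\det(g)\,\varpi(\alpha).\]
\end{lemma}
\begin{proof} The locus of smooth fibres is connected, so these maps lie in one coset $W\gamma$, for some diagram automorphism $\gamma$. Define an action on $\frakh$ by the formula above, with $\gamma$ in place of $\bar g$. By Theorem \ref{rdp}(ii), it covers the action of $g$ on $\mathrm{Def}$, and the isomorphism $\tilde S_\varpi\to\tilde S_{g\varpi}$ induces $\gamma$ on $Q$ for general $\varpi$.

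We thus obtain a birational self-map of $\tilde\calS$ that is an isomorphism in codimension one. It preserves the set of divisor classes that are positive on all simple roots. By Theorem \ref{rdp}(iii), these are the classes that are ample over $\calS\times_{\mathrm{Def}}\frakh$, so the map is an automorphism. Restricting to $\varpi=0$ gives $\gamma=\bar g$.
\end{proof}

\subsection{Clusters}

We will magnify the degeneration repeatedly around the points of $\Sigma$. At each stage we meet an object of the following kind.

\begin{definition} A \emph{cluster} $c$ is a germ $(\calU,p)$ of a smoothing of an RDP over the disc with coordinate $s=t^{1/n}$, whose fibres for $s\neq0$ are identified with open subsets of the fibres of $X$. It comes with an integer $k=k_c\geq1$ such that $\sigma^k$ acts on $(\calU,p)$, and a rational number $m_c^-$ such that $t^{-m_c^-}\omega$ generates the relative dualising sheaf at $p$. \end{definition}

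We write $X_c$ for the rigid space of points that specialise to $p$, and $\Phi_c\subset H_2(X_t,\Z)$ for the system of vanishing roots. We will replace $n$ by a multiple whenever a fractional power of $t$ requires it. Each $p\in\Sigma$ defines a cluster, in which $k$ is the length of the $\sigma$-orbit of $p$ and $m_c^-=m_0$.

Let $c$ be a cluster. Linearising on the local universal cover, we may identify the central fibre with $(S,0)$ in such a way that $\sigma^k$ acts by an element $g\in GL_2(\C)$ of finite order. Take $G$ to be generated by $g$ and the scalars. A deformation with an action of a finite group is induced equivariantly from the equivariant miniversal deformation; this is proved formally in \cite{rim}, and convergence follows from \cite{bm}. So we may assume that $\calU$ is the germ of the family $S_{b(s)}$, where
\[b(0)=0,\qquad b(\zeta^{-k}s)=g\,b(s),\qquad \sigma^k(x,s)=(gx,\zeta^{-k}s).\]
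We have $\omega=u\,t^{m_c^-}\eta$ for a unit $u$. As $\omega$ is invariant and $t^{m_c^-}\eta$ is an eigenvector, the latter is invariant too, and we may use it in place of $\omega$ to compute volumes.

The arc $b$ is not identically zero, so
\[\lambda_c=\min_j\frac{2v(b_j)}{e_j}\]
is finite and positive. We call $m_c=m_c^-+\lambda_c$ the \emph{level} of $c$.

For rational $\lambda$ with $0<\lambda\leq\lambda_c$, rescale by the scalar $t^{\lambda/2}$, putting $x_i=t^{\lambda w_i/2}x_i'$ and $b_j=t^{\lambda e_j/2}b_j'$. This gives a family $S_{b'(s)}$, with $\eta=t^\lambda\eta'$, on whose coordinates $\sigma^k$ acts by
\[\varphi_\lambda=e^{\pi ik\lambda}g\in G.\]
For $\lambda<\lambda_c$ its central fibre is $S$. For $\lambda=\lambda_c$ its central fibre is a surface $B=S_{\bar b}$, where $\bar b\neq0$ is fixed by $\varphi:=\varphi_{\lambda_c}$. The germs of this last family at the singular points of $B$ are again clusters $c'$, which we call the \emph{children} of $c$. Here $m_{c'}^-=m_c$, and $k_{c'}/k$ is the length of the $\varphi$-orbit of the singular point.

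For $\lambda=\lambda_c$, lift $b'(s)$ to an arc $\varpi(s)$ in $\frakh$ and put $\bar\varpi=\varpi(0)\neq0$. In the resulting marking, $\theta^k$ acts on $Q$ by an element $\psi\in W\bar g$, by Lemma \ref{lift}. Comparing periods gives $\varpi(\zeta^{-k}s)\circ\psi=\det(\varphi)\varpi(s)$, and so
\begin{equation}\label{eigen}\bar\varpi\circ\psi=\det(\varphi)\,\bar\varpi.\end{equation}
By Theorem \ref{rdp}(iii), the root systems of the children are the irreducible components of the proper subsystem
\[\Phi_c'=\{\alpha\in\Phi_c:\bar\varpi(\alpha)=0\}.\]

\begin{lemma}\label{order} If $\alpha\in\Phi_c-\Phi_c'$, then $\ord(\alpha)=m_c$. \end{lemma}
\begin{proof} Represent $\alpha$ by cycles in $\tilde S_{\varpi(s)}$ that vary continuously up to $s=0$. On these cycles $t^{-m_c}\omega=u\eta'$, and $u$ tends uniformly to $u(p)$. So $t^{-m_c}\int_\alpha\omega$ tends to $u(p)\bar\varpi(\alpha)\neq0$. \end{proof}

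Starting from $\Sigma$ and passing repeatedly to children, we obtain a finite forest of clusters, since the rank drops at each step. We make the choices above for one cluster in each $\sigma$-orbit and transport them to the others. Then $\sigma$ acts on the forest, and the orbit of $c$ has length $k_c$.

\subsection{Volumes}

Let $\tilde B$ be the minimal resolution of $B$. Define a periodic function of $d$ by
\begin{equation}\label{Ac}A_c(d)=I(\tilde B,\varphi^j)-I(\tilde S,\varphi^j)\quad\text{if }d=jk,\end{equation}
and $A_c(d)=0$ if $k\nmid d$. Similarly, put $J_c(d)=I(\tilde S,g^j;E)$ if $d=jk$. For $k\nmid d$ we set both $J_c(d)$ and $\vol_d(X_c)$ equal to zero.

\begin{prop}\label{recursion} For all $d\geq 1$,
\[\vol_d(X_c)-\LL^{-dm_c^-}J_c(d)=\LL^{-dm_c}A_c(d)+\sum_{c'}\big(\vol_d(X_{c'})-\LL^{-dm_{c'}^-}J_{c'}(d)\big),\]
where $c'$ runs over the children of $c$.
\end{prop}
\begin{proof} We may assume that $d=jk$. Define the \emph{scale} of a point $y$ to be
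\[\lambda(y)=\min_i 2v(x_i(y))/w_i,\]
so that $X_c$ consists of the points of positive scale. Only finitely many scales less than $\lambda_c$ occur among the $K(d)$-points. The points of scale $\lambda<\lambda_c$ are those that specialise to $S-\{0\}$ in the family rescaled by $\lambda$. By Lemma \ref{fixed}, the total volume of all such points is
\[N(d)=\sum_{0<\lambda<\lambda_c}\LL^{-d(m_c^-+\lambda)}I(S-\{0\},\varphi_\lambda^j).\]

This expression depends on the arc $b$ only through $\lambda_c$. It is therefore also the volume of the same range of scales in the constant family with fibre $\tilde S$, on which $\sigma^k$ acts by $g$, with the form $t^{m_c^-}\eta$. In the constant family, the points of positive scale are those that specialise to $E$. The points of scale at least $\lambda_c$ are all of the integral points of the rescaled family, which is again constant. Applying Lemma \ref{fixed} twice, we get
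\begin{equation}\label{neck}N(d)=\LL^{-dm_c^-}J_c(d)-\LL^{-dm_c}I(\tilde S,\varphi^j).\end{equation}

Returning to $X_c$, the points of scale at least $\lambda_c$ are the integral points of the family with central fibre $B$. Their volume is
\[\LL^{-dm_c}I(B_{\mathrm{sm}},\varphi^j)+\sum_{c'}\vol_d(X_{c'}).\]
Since $I(\tilde B,\varphi^j)=I(B_{\mathrm{sm}},\varphi^j)+\sum_{c'}J_{c'}(d)$, the result follows.
\end{proof}

The next proposition settles the question of cancellation. A single integer of constant sign decides whether or not $A_c$ vanishes.

\begin{prop}\label{sign} Put $\delta_c=\delta(\Phi_c,\psi)-\delta(\Phi_c',\psi)$. Then
\begin{itemize}
\item[(i)] the mean value of $\chi(A_c(jk))$, as $j$ varies, is $-\delta_c$;
\item[(ii)] $\delta_c\geq0$;
\item[(iii)] if $\delta_c=0$, then $A_c(d)=0$ in $\calM'$ for all $d$.
\end{itemize}
\end{prop}
\begin{proof} Let $V$ and $V'$ be the rational spans of $\Phi_c$ and $\Phi_c'$.

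We begin with (i). The Euler characteristic of $I(U_0,\varphi^j)$ is that of the fixed locus, which is the Lefschetz number of $\varphi^j$. Both $\tilde B$ and $\tilde S$ have homology only in degrees $0$ and $2$. So the mean value is
\[\dim H_2(\tilde B,\Q)^\varphi-\dim H_2(\tilde S,\Q)^\varphi.\]
The scalars act trivially on homology and $\psi\in W\bar g$, so the second term is $o(\Phi_c,\psi)$.

In $H_2(\tilde B,\Q)$, the subspace $V'$ has a basis of exceptional curves, which $\varphi$ permutes. By Lemma \ref{lift}, applied to the children, there are $o(\Phi_c',\psi)$ orbits. The quotient $V/V'$ is $H_2(B,\Q)$. On it $\varphi$ acts as $\psi$, because the specialisation map commutes with $\sigma^k$ and with parallel transport. So the first term is $o(\Phi_c',\psi)+\dim V^\psi-\dim(V')^\psi$, which proves (i).

For (ii), choose $w'$ in the Weyl group of $\Phi_c'$ such that $\psi'=w'\psi$ preserves a base of $\Phi_c'$. Then $o(\Phi_c,\psi')=o(\Phi_c,\psi)$, and
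\[\dim V^{\psi'}=o(\Phi_c',\psi)+\dim(V/V')^\psi.\]
Thus $\delta_c=\delta(\Phi_c,\psi')$, which is non-negative by Lemma \ref{defect}.

Finally, suppose that $\delta_c=0$. By Lemma \ref{defect}, the element $\psi'\in W\bar g$ preserves a base of $\Phi_c$, so $\psi'=w\bar gw^{-1}$ for some $w\in W$. As $w'$ fixes $\bar\varpi$, equation \eqref{eigen} holds with $\psi'$ in place of $\psi$. Hence $\varpi_1=\bar\varpi\circ w$ satisfies $\varpi_1\circ\bar g=\det(\varphi)\varpi_1$. In other words, $\varpi_1$ is a point of $\frakh$ over $\bar b$ that is fixed by $\varphi$.

Consider the auxiliary arc $t^{\lambda_c/2}\cdot\bar b$ in $\mathrm{Def}$. It is equivariant for the same action of $\sigma^k$ as the arc $b$. We compute in two ways the volume of the points of positive scale on the minimal resolution of its generic fibre.

Firstly, the scales below $\lambda_c$ contribute $N(d)$, and rescaling by $\lambda_c$ gives the constant family with fibre $\tilde B$. By \eqref{neck}, the volume is
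\[N(d)+\LL^{-dm_c}I(\tilde B,\varphi^j)=\LL^{-dm_c^-}J_c(d)+\LL^{-dm_c}A_c(d).\]
Secondly, the auxiliary arc has the equivariant lift $t^{\lambda_c}\varpi_1$ to $\frakh$. By Lemma \ref{lift}, the pull-back of $\tilde\calS$ along this lift is a smooth equivariant model, with central fibre $\tilde S$ acted on by $g$. By Lemma \ref{fixed}, the volume is $\LL^{-dm_c^-}J_c(d)$. Therefore $A_c(d)=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We can now assemble the results of the last three sections.

\begin{proof}[Proof of Theorem \ref{main}] For $m>m_0$, let $\Phi_{\geq m}$ and $\Phi_{>m}$ be the sets of $\alpha\in\Phi$ with $\ord(\alpha)\geq m$ and $\ord(\alpha)>m$. By Lemma \ref{order}, the order of a root is the level of the smallest cluster containing it. So $\Phi_{\geq m}$ is a root system, whose irreducible components are the $\Phi_c$ with $m_c^-<m\leq m_c$. It is empty for large $m$. The system $\Phi_{>m}$ is obtained from it by replacing $\Phi_c$ with $\Phi_c'$ for each cluster of level $m$. By Proposition \ref{local} we have $R_m=(\Phi_{\geq m})^0$. This proves (i), and Lemma \ref{defect} gives
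\begin{equation}\label{rho}\rho(m)=\delta(\Phi_{\geq m},\theta),\qquad\rho(m^+)=\delta(\Phi_{>m},\theta).\end{equation}

We have $\vol_d(X)=\vol_d(X^\circ)+\sum_{c\in\Sigma}\vol_d(X_c)$. Applying Proposition \ref{recursion} throughout the forest gives the formula in (ii), with
\begin{equation}\label{Am}A_m=\sum_{c\,:\,m_c=m}A_c\end{equation}
and
\[Z_0(T)=\sum_{d\geq1}\Big(\vol_d(X^\circ)+\LL^{-dm_0}\sum_{c\in\Sigma}J_c(d)\Big)T^d.\]
The series $Z_0$ has the required form by Proposition \ref{nc}, as each $J_c$ is periodic.

Next we prove (iii). By Proposition \ref{sign}(i), the mean of $\chi(A_c(d))$ over all $d$ is $-\delta_c/k_c$. So the mean of $\chi(A_m(d))$ is $-\sum\delta_c$, where the sum is over representatives of the $\sigma$-orbits of clusters of level $m$. The defect of $\theta$ is additive over orbits of irreducible components, and on an orbit of length $k$ it equals the defect of $\theta^k$ on one member. Hence, by \eqref{rho},
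\[\sum\delta_c=\delta(\Phi_{\geq m},\theta)-\delta(\Phi_{>m},\theta)=\rho(m)-\rho(m^+).\]
Every term on the left is non-negative. If the sum is zero then every term is zero, and $A_m=0$ by Proposition \ref{sign}(iii).

It remains to prove (iv). Let $P$ be the set in the statement. By (ii) and (iii), multiplying $Z$ by suitable factors $1-\LL^aT^b$, with $a,b$ integers and $a/b\in P$, gives an element of $\calM'[T]\cap\calM[[T]]=\calM[T]$. So $P$ is admissible.

Conversely, fix a transcendental real number $q>1$. Specialise $\calM'\to\mathbb{R}$ by evaluating virtual Poincar\'e polynomials at $q^{1/2}$, so that $\LL\mapsto q$. If $\rho(m)>\rho(m^+)$ then some $\chi(A_m(d))$ is nonzero, so $A_m$ specialises to a nonzero periodic sequence. The corresponding term in (ii) becomes a rational function with at least one pole, all of whose poles lie on the circle $|T|=q^m$. The same holds for $Z_0$ and the circle $|T|=q^{m_0}$, since by Proposition \ref{nc} infinitely many of its coefficients are nonzero. These circles are disjoint, so the specialisation of $Z$ has a pole on each of them. As $1-q^aT^b$ vanishes only on $|T|=q^{-a/b}$, every admissible set contains $P$.
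\end{proof}

\begin{proof}[Proof of Corollary \ref{kulcor}] The step function $\rho$ is eventually zero, and $\rho(m)=0$ exactly when $R_m$ is empty. So (a) and (b) are equivalent by Theorem \ref{main}(iv). Theorem \ref{hnthm} shows that (c) implies (a).

Assume (b). Then no root of $\Phi$ has orbit sum zero, so $\theta$ preserves a base of $\Phi$ by Lemma \ref{defect}. Take $n$ divisible enough that, for each $p\in\Sigma$, the arc $b(s)$ lifts to an arc $\varpi(s)$ in $\frakh$. Since $\theta^k$ preserves a base of the root system at $p$, we may choose the lift so that $\theta^k$ acts as $\bar g$ in the corresponding marking. Comparing periods gives $\varpi(\zeta^{-k}s)\circ\bar g=\det(g)\varpi(s)$, so the lift is equivariant.

By Lemma \ref{lift}, the pull-back of $\tilde\calS$ is a simultaneous resolution of $(\calY,p)$ on which $\sigma^k$ acts. Choose it at one point of each orbit in $\Sigma$, and transport it by $\sigma$ to the others. The resulting modification of $\calY$ is an algebraic space \cite{art}. It is an isomorphism in codimension one, so by Proposition \ref{model} it is an equivariant Kulikov model.
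\end{proof}

\begin{proof}[Proof of Corollary \ref{twenty}] The lattice $H_2(X_t,\Z)$ has signature $(3,19)$, so $\rho\leq19$. As $\rho$ is non-increasing and integer valued, it has at most $19$ jumps. Hence there are at most $20$ poles.

To construct examples, let $f_0$ be a plane sextic with A-D-E singularities of total Milnor number at most $19$. Plane curves of degree $e\geq5$ deform the singularities of a reduced curve versally and independently when the total Tjurina number is less than $4(e-1)$; see \cite{dpw}. This applies to $f_0$, and hence to the RDP's of $\{z^2=f_0\}$.

Assign a positive integer $a_i$ to each simple root $\alpha_i$ of these RDP's. Define arcs in the spaces $\frakh$ by $\varpi(\alpha_i)=t^{a_i}$, and lift their images to an arc $f_t$ of sextics. No root vanishes identically on these arcs. So, by Hensel's lemma, we may truncate $f_t$ to a polynomial in $t$ whilst keeping $\varpi$ single valued and the orders of all roots unchanged.

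Let $X$ be the family $z^2=tf_t$, with $\omega=dx\wedge dy/z$ in affine coordinates. After adjoining $t^{1/2}$ it becomes $z^2=f_t$, which we may take as the model $\calY$. In particular $m_0=-\frac12$. The monodromy of $z^2=f_t$ is trivial on $\Phi$, and $\theta$ differs from it by the covering involution, which acts as $-1$ on primitive homology. So $\theta=-1$ on $\Phi$. By Proposition \ref{local} and Lemma \ref{order}, the system $R_m$ is generated by the $\alpha_i$ with $a_i\geq m-m_0$.

Now let $f_0$ be the union of the six lines through pairs of four points in general position. It has four triple points and three nodes, so $\Phi$ is of type $4D_4+3A_1$. Assign the integers $1,\ldots,19$ to the simple roots, giving $1,\ldots,4$ to the central nodes of the $D_4$ diagrams. Then each $R_m$ is a sum of systems of types $A_1$ and $D_4$, so $\rho(m)$ is its rank by Table \ref{minustab}. The poles are therefore the twenty numbers $\frac12-j$ with $0\leq j\leq19$.
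\end{proof}

\begin{remark}\label{nonpole} In the same construction, take $f_0$ to have a single ordinary cusp and let $(a_1,a_2)=(1,2)$. As $m$ increases, $R_m$ passes from $A_2$ to $A_1$ at $m=\frac12$, and from $A_1$ to the empty set at $m=\frac32$. By Table \ref{minustab}, both $A_2$ and $A_1$ have one orbit. So the poles are $\frac12$ and $-\frac32$. The number $-\frac12$ is not a pole, although $\frac12$ is the order of the period of a vanishing cycle on which the monodromy acts as $-1$. \end{remark}

\end{document}
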